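\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{meta}[thm]{Meta-Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T^d}
\newcommand{\PP}{\mathcal P(\mathbb T^d)}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Selection by vanishing common noise on the torus]
{A vanishing common noise selects the minimizers of potential mean field games on the torus}
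\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mean field games, selection of equilibria, common noise, master equation,
Fourier coefficients, semi-concavity.}
\subjclass[2020]{35Q89, 49N80, 60H15, 60H50, 91A16}

\begin{abstract}
Without monotonicity, a potential mean field game may have many equilibria. We prove that
a vanishing common noise selects those that minimize the potential, on the torus of any
dimension and for general smooth couplings. The noise is a translation invariant Gaussian
velocity field, diagonal in the Fourier basis. It is chosen independently of the game, and
the costs are left unchanged. For every intensity $\e>0$ below a threshold that does not
depend on the game, there is exactly one equilibrium. As $\e$ tends to $0$, it concentrates
on the optimal trajectories of the mean field control problem. For almost every initial
distribution, its value converges, after centering, to the weak solution of the master
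equation constructed by Cecchin and Delarue. The mean square error is $O(\e)$ when the noise
is regular enough. The proof reads the stochastic mean field game system on its Fourier
coefficients. This shows that best responses lie in the Cameron--Martin space of the noise,
although the noise itself is $d/2$ derivatives rougher.
\end{abstract}

\maketitle

\section{Introduction}

A mean field game (MFG) describes the equilibria of a continuum of players who interact
through their distribution \cite{HMC,LL}. Monotone couplings yield a unique equilibrium and
a smooth value, which solves the master equation \cite{CDLL}. In general there are several
equilibria, and one needs a reason to prefer some of them. A natural proposal is to expose
the population to a small common noise, to prove that the perturbed game has only one
equilibrium, and to let the noise vanish. We carry out this program for potential games on
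the torus $\T$.
\vskip5pt

\textit{A short review of selection results.}
Delarue and Foguen Tchuendom \cite{DFT} completed the program for a scalar linear quadratic
game. On a finite state space, a Wright--Fisher noise restores uniqueness \cite{BCCD}, and
Cecchin and Delarue \cite{CD1} proved that its vanishing limit selects the minimizers of a
potential game, with suitable corrections to the dynamics and the costs. Recent selection
theorems on continuous state spaces rely on a linear quadratic structure \cite{CDi} or on
submodularity \cite{Sub}. For general couplings, uniqueness was restored in \cite{Del} by a
noise acting on a space of random variables, and in dimension one in \cite{DO} by the
rearranged stochastic heat equation. To our knowledge, the vanishing noise limit has not
been identified for general potential games on any continuous state space.

A candidate for the limit is known. In \cite{CD}, Cecchin and Delarue study potential games
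on $\T$ without common noise. They treat functions of a measure as functions of its Fourier
coefficients, and they put a probability $\mathbb P$ of Gaussian type on these coefficients.
They show that the associated mean field control problem (MFCP) has a unique minimizer for
$\mathbb P$ almost every initial condition. They also characterize the derivative of its
semi-concave value as the unique weak solution of the master equation. Their paper does not
address whether a perturbation of the game selects this solution. We prove that a common
noise does.
\vskip5pt

\textit{The noise and the main obstruction.}
All the players are transported by the same random velocity field, as in Kraichnan's model
\cite{Kra}, see also \cite{CF}. We take for this field a cylindrical Wiener process on the
Sobolev space $H^s$. If the feedback of the population belongs to $H^s$, then Girsanov's
theorem removes it from the forward equation. This way of decoupling a forward-backward
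system is classical \cite{AM}. In MFG theory, it is applied to the private noise in
\cite{CL}, and to the common noise of a linear quadratic game in \cite{DV}. The iteration in
Section \ref{se:4} is close in spirit to the tilted scheme of \cite{DV}.

The difficulty is that the samples of the noise only belong to $H^r$ for $r<s-d/2$. The
feedback is built from the gradient of the solution to a backward equation whose coefficients
come from the same noise. We thus need this gradient to be $d/2$ derivatives smoother than
the noise. Increasing $s$ leaves the gap unchanged.
\vskip5pt

\textit{Equations on the Fourier coefficients.}
We borrow from \cite{CD} the idea of working mode by mode, in the basis that diagonalizes the
Laplacian. Here this basis also diagonalizes the covariance of the noise. Distinct modes of
the noise enter the backward equation through distinct martingale integrands. Summing them
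at a fixed output frequency, before taking any norm, gains exactly the missing $d/2$
derivatives (Lemma \ref{lem:key}). Uniqueness follows, with or without a potential.

In the potential case, we then show that the equilibrium solves the noisy MFCP, whose value
is semi-concave uniformly in the intensity of the noise. This is where the approach of
\cite{CD} is used a second time. Along each Fourier direction, uniform convergence of
semi-concave functions forces convergence of their derivatives, with a rate.
\vskip5pt

\textit{Scope and further prospects.}
The proof needs a non-degenerate private noise and smoothing couplings. We do not claim that
our rate is optimal. On the $\mathbb P$-null set of initial conditions with several
minimizers, every limit is a mixture of minimizers, but we only compute its weights in
symmetric situations.
\vskip5pt

\paragraph{\bf Organization and references to the main results}
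Section \ref{se:2} presents the model and summarizes the results. Section \ref{se:3}
contains the Fourier estimates. Existence and uniqueness for the noisy game are proved in
Section \ref{se:4}, see Theorem \ref{thm:unique}. The selection results are Theorems
\ref{thm:selection} and \ref{thm:master} in Section \ref{se:5}.
\vskip5pt

\paragraph{\bf Useful notation}
We fix $T>0$ and an integer $s>d/2+1$.

\textit{Fourier basis.}
We let $c_0=1$. For $k\in\Z^d\setminus\{0\}$, we let $c_k(x)=\sqrt2\cos(2\pi k\cdot x)$ if
the first non-zero entry of $k$ is positive, and $c_k(x)=\sqrt2\sin(2\pi k\cdot x)$
otherwise. The bracket $\la\cdot,\cdot\ra$ pairs functions with distributions. With
$\lambda_k=(1+4\pi^2|k|^2)^{1/2}$, the norm of $H^r=H^r(\T)$ is given by
$\|\phi\|_r^2=\sum_k\lambda_k^{2r}\la c_k,\phi\ra^2$, and $(\cdot,\cdot)_r$ is the inner
product. Thus $(\Delta\phi,\phi)_r=\|\phi\|_r^2-\|\phi\|_{r+1}^2$. The same notation is used
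for vector fields. We write $\|\cdot\|_*=\|\cdot\|_{-s-1}$.

\textit{Functional spaces.}
The space $H^s$ is an algebra contained in $\mathcal C^1$, and $H^{s+1}$ is compactly
embedded in $\mathcal C^2$. If $\Psi$ is smooth on $\T\times\R^d$, then
$\phi\mapsto\Psi(\cdot,\phi)$ is Lipschitz on bounded subsets of $H^s$, and Moser's
inequality holds \cite[Chapter 13, \S3]{Tay}:
\begin{equation}\label{eq:moser}
\|\Psi(\cdot,\phi)\|_s\le C(\|\phi\|_\infty)\,(1+\|\phi\|_s).
\end{equation}

\textit{Probability measures.}
The space $\PP$ is compact for the $1$-Wasserstein distance $d_{W_1}$. We have
$\|\mu\|_{-s}\le C|\mu|(\T)$ for a finite measure $\mu$, and
$\|m-m'\|_{-s}\le Cd_{W_1}(m,m')$ on $\PP$. By compactness, $d_{W_1}$ and $\|\cdot\|_*$ are
uniformly equivalent on $\PP$.

\section{The noisy game and the control problem}\label{se:2}

\subsection{The game and the standing assumption}
For $j=(k,i)\in\Z^d\times\{1,\dots,d\}$, let
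\[
\sigma_j=\lambda_k^{-s}c_k\,e_i,
\]
where $(e_i)$ is the canonical basis of $\R^d$. These fields form an orthonormal basis of
$H^s(\T;\R^d)$. They satisfy $\sum_j\|\sigma_j\|_{\mathcal C^1}^2<\infty$ and
$\sum_j\sigma_j\otimes\sigma_j=\kappa I_d$, with $\kappa=\sum_k\lambda_k^{-2s}$. We set
\[
K=(4^{s+1}d\kappa)^{1/2},\qquad \e_0=\frac1{4K},\qquad \nu=\frac{1+\kappa\e^2}2 .
\]
The intensity $\e$ always lies in $[0,\e_0]$, so that $1\le2\nu\le2$. The threshold $\e_0$
depends on $d$ and $s$ only. The following conditions hold throughout.
\begin{itemize}
\item[(A1)] The Hamiltonian $H$ is smooth on $\T\times\R^d$. The derivatives $\partial_xH$,
$\partial^2_{xx}H$ and $\partial^2_{pp}H$ are bounded, and $\partial^2_{pp}H$ is uniformly
positive definite.
\item[(A2)] The couplings $m\mapsto f(m)=f(\cdot,m)$ and $m\mapsto g(m)=g(\cdot,m)$ are
Lipschitz from $(\PP,\|\cdot\|_*)$ to $H^{s+1}$.
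\end{itemize}
Condition (A2) holds for smooth functions of $x$ and of convolutions of $m$ with smooth
kernels. By (A1), the Lagrangian $L(x,a)=\sup_p[-a\cdot p-H(x,p)]$ is smooth, and it is
Lipschitz in $x$ uniformly in $a$. Moreover, for some $c>0$,
\begin{equation}\label{eq:ell}
\ell(x,a,p):=L(x,a)+a\cdot p+H(x,p)\ge c\,|a+\partial_pH(x,p)|^2,
\end{equation}
and $\ell$ vanishes when $a=-\partial_pH(x,p)$.

A \emph{set-up} is a filtered probability space $(\Omega,(\cG_t)_{t\le T},\bP)$ satisfying
the usual conditions, together with independent $(\cG_t)$-Brownian motions $W=(W^j)_j$. We
write $\E_t$ for the conditional expectation given $\cG_t$. An \emph{environment} on $[t,T]$
is a continuous adapted process $(m_r)_{t\le r\le T}$ with values in $\PP$.

The player lives on the product of $\Omega$ with a second space, which carries a
$d$-dimensional Brownian motion $B$ and the randomness of the initial state. A control
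$\alpha$ is a square integrable process, progressively measurable for the product filtration.
The state and the cost are
\begin{gather}
dX_r=\alpha_r\,dr+dB_r+\e\sum_j\sigma_j(X_r)\,dW_r^j,\label{eq:state}\\
\E\Bigl[\int_t^T\bigl(L(X_r,\alpha_r)+f(X_r,m_r)\bigr)dr+g(X_T,m_T)\Bigr].\label{eq:cost}
\end{gather}

\begin{defn}
An environment $m$ on $[t,T]$ is an equilibrium if, when $X_t$ has conditional law $m_t$
given $\cG_t$, some minimizer of \eqref{eq:cost} satisfies $\mathcal L(X_r\,|\,\cG_r)=m_r$
for all $r\in[t,T]$.
\end{defn}

The filtration may be larger than that of $W$. Equilibria that depend on an additional public
signal, in the spirit of the weak solutions of \cite{CDL}, are therefore allowed. We will see
that equilibria are the solutions of the system
\begin{align}
dm_r&=\bigl[\nu\Delta m_r-\dv(b_rm_r)\bigr]dr-\e\sum_j\dv(\sigma_jm_r)\,dW_r^j,\label{eq:FP}\\
du_r&=-\bigl[\nu\Delta u_r+\e Sz_r-H(\cdot,\nabla u_r)+f(m_r)\bigr]dr
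+\sum_jz_r^j\,dW_r^j+dN_r,\label{eq:HJ}
\end{align}
with $u_T=g(m_T)$ and $b_r=-\partial_pH(\cdot,\nabla u_r)$. Here $N$ is a martingale
orthogonal to $W$, and
\[
Sz:=\sum_j\sigma_j\cdot\nabla z^j .
\]

\subsection{The mean field control problem}
In this subsection and in Section \ref{se:5}, we also assume that the game is potential.
\begin{itemize}
\item[(A3)] There is $F:\PP\to\R$ such that
$F(m')-F(m)=\int_0^1\la f((1-y)m+ym'),m'-m\ra\,dy$ for all $m,m'$. There is a function $G$
related to $g$ in the same way.
\end{itemize}
Given $(t,m)\in[0,T]\times\PP$ and a bounded measurable field $b$ on $[t,T]\times\T$, let
$\bar m$ solve
\begin{equation}\label{eq:FP0}
\partial_r\bar m_r=\tfrac12\Delta\bar m_r-\dv(b_r\bar m_r),\qquad\bar m_t=m.
\end{equation}
The MFCP without common noise is
\[
V(t,m)=\inf_bJ^0(b),\qquad
J^0(b)=\int_t^T\bigl(\la L(\cdot,b_r),\bar m_r\ra+F(\bar m_r)\bigr)dr+G(\bar m_T).
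\]
We call $\cM(t,m)$ its set of optimal trajectories.

Fix $q\ge5$ and independent standard Gaussian variables $(\xi_k)_{k\neq0}$, and consider the
series
\begin{equation}\label{eq:series}
1+\sum_{k\ne0}|k|^{-qd}\xi_kc_k .
\end{equation}
Let $\mathbb P_n$ be the law of its partial sum over $|k|_\infty<n$, conditioned to be
positive on $\T$. We use the following known results. They are Propositions 2.2, 2.6 and 5.2
and Theorems 3.5, 3.10, 4.4 and 5.4 of \cite{CD}, together with Remark 4.7 there. They rely in
part on \cite{BC}.

\begin{prop}\label{prop:CD}
$(i)$ For every $(t,m)$, $J^0$ has a minimizer. Each minimizer has the form
$-\partial_pH(\cdot,\nabla u^*)$, where $(m^*,u^*)$ is a deterministic classical solution of
\eqref{eq:FP}--\eqref{eq:HJ} with $\e=0$.

$(ii)$ The sequence $(\mathbb P_n)$ converges weakly to a probability $\mathbb P$ on $\PP$
with full support. Almost every $m$ under $\mathbb P$ has a continuous positive density.

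$(iii)$ For every $t$ and $\mathbb P$ almost every $m$, the set $\cM(t,m)$ has a single
element $m^*$, and for each $k\ne0$ the function $y\mapsto V(t,m+yc_k)$ has derivative
$\la u_t^*,c_k\ra$ at $y=0$.

$(iv)$ The function $\mathcal V(t,m):=u_t^*-\int_{\T}u_t^*\,dx$ coincides $\mathbb P$ almost
everywhere with the unique weak solution of the conservative master equation, in the
one-sided Lipschitz class of \cite[Theorem 5.4]{CD}.
\end{prop}

Item $(iv)$ only serves to interpret our limit.

\begin{rem}
Non-minimizing equilibria are not exceptional. Take $t=0$, $H=|p|^2/2$, $f=0$ and
$g(m)=-\chi\la\phi,m\ra\phi$, with $\phi(x)=\cos(2\pi x_1)$. By the Cole--Hopf transform, the
deterministic equilibria for $\e=0$ correspond to the roots of $a=\chi\psi_m'(a)$, where
$\psi_m(a)=\la\log(e^{T\Delta/2}e^{a\phi}),m\ra$. As $a\to\pm\infty$, $\psi'_m(a)$ tends to
$\pm1$ uniformly in $m$. For large $\chi$, every initial condition thus has at least three
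equilibria.
\end{rem}

\subsection{Summary of the main results}

\begin{meta}
Under \emph{(A1)--(A2)} and for $0<\e\le\e_0$, every initial condition $(t,m)$ gives exactly
one equilibrium $m^\e$. It is adapted to the common noise, and the value $U^\e(t,m)$ of the
player is Lipschitz in $m$.
\end{meta}

\begin{meta}
Under \emph{(A1)--(A3)}, the distance from $m^\e$ to $\cM(t,m)$ tends to $0$ in probability
as $\e\to0$, for every $(t,m)$. For every $t$ and $\mathbb P$ almost every $m$, we have
$m^\e\to m^*$ and $U^\e(t,m)\to u_t^*$. If $s\ge(q+1)d$, the centered value converges to
$\mathcal V$ in $L^2(\mathbb P\otimes dx)$ at the rate $\sqrt\e$.
\end{meta}

The first statement is made precise in Theorem \ref{thm:unique}, and the second in Theorems
\ref{thm:selection} and \ref{thm:master}.

\section{Fourier analysis of the stochastic system}\label{se:3}

All the constants in this section are independent of $\e\in[0,\e_0]$ and of the set-up.

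\subsection{The basic inequality}
For $z=(z^j)_j$, we write $|z|^2=\sum_j\|z^j\|_{s+1}^2$. Since $\sum_j\|\sigma_j\|_s^2$ is
infinite, the next bound cannot be obtained term by term.

\begin{lem}\label{lem:key}
We have $\|Sz\|_s\le K|z|$ and $\sum_j\|\dv(\sigma_j\mu)\|_*^2\le K^2\|\mu\|_{-s}^2$.
\end{lem}

\begin{proof}
It is enough to treat finite families $z$. A hat denotes a complex Fourier coefficient. The
coefficients of $c_k$ are supported by $\{k,-k\}$ and have modulus at most $1$. Hence, for
$n\in\Z^d$,
\[
|\widehat{Sz}(n)|\le\sum_{k,i,\pm}\lambda_k^{-s}\lambda_{n\pm k}\,
|\widehat{z^{k,i}}(n\pm k)|.
\]
The Cauchy--Schwarz inequality gives
\[
|\widehat{Sz}(n)|^2\le2d\Bigl(\sum_k\lambda_k^{-2s}\lambda_{n-k}^{-2s}\Bigr)
\sum_{k,i,\pm}\lambda_{n\pm k}^{2s+2}\,|\widehat{z^{k,i}}(n\pm k)|^2 .
\]
Since $\lambda_n^{2s}\le2^{2s-1}(\lambda_k^{2s}+\lambda_{n-k}^{2s})$, the sum in parentheses
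is at most $4^s\kappa\lambda_n^{-2s}$. Multiplying by $\lambda_n^{2s}$ and summing over $n$
proves the first bound. The second one is its dual, because
$\la Sz,\mu\ra=-\sum_j\la z^j,\dv(\sigma_j\mu)\ra$.
\end{proof}

\subsection{The forward equation}
A \emph{drift} is a bounded progressively measurable process with values in $H^s(\T;\R^d)$.
Equation \eqref{eq:FP} is understood after pairing with each $c_k$.

\begin{lem}\label{lem:forward}
Given a drift $b$ and a $\cG_t$-measurable initial condition, exactly one environment $m$
solves \eqref{eq:FP}. It is the conditional law of the state \eqref{eq:state} controlled by
$\alpha_r=b_r(X_r)$. The following bounds hold with a constant $C$ depending only on $d,s,T$
and on the bound for $b$.

$(i)$ If $m'$ solves \eqref{eq:FP} with a drift $b'$, and if $t\le\tau\le T$, then
\[
\sup_{t\le r\le\tau}\E\|m'_r-m_r\|_*^2\le C\,\E\|m'_t-m_t\|_*^2
+C(\tau-t)\,\E\int_t^\tau\la|b'_r-b_r|^2,m'_r\ra\,dr .
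\]

$(ii)$ If moreover $b'=b$, then $\E_t\|m'_\tau-m_\tau\|_*^4\le C\|m'_t-m_t\|_*^4$.

$(iii)$ If $\bar m$ solves \eqref{eq:FP0} pathwise, with the drift $b$ and $\bar m_t=m_t$,
then
\[
\E\sup_{t\le r\le T}\|m_r-\bar m_r\|_*^2+\E\int_t^T\|m_r-\bar m_r\|_{-s}^2\,dr\le C\e^2 .
\]
\end{lem}

\begin{proof}
The equation for $X$ has Lipschitz coefficients. It\^o's formula for $c_k(X_r)$, averaged
over the private randomness, shows that its conditional law solves \eqref{eq:FP}. Uniqueness
will follow from $(i)$.

Let $\mu=m'-m$ and $\Theta=\|\mu\|_*^2$. We apply It\^o's formula to $\la c_k,\mu_r\ra^2$ and
sum with the weights $\lambda_k^{-2s-2}$. The series converge by Lemma \ref{lem:key}, since
$\|\mu\|_{-s}$ is bounded. We obtain
\[
d\Theta=\Bigl[2\nu\bigl(\Theta-\|\mu\|_{-s}^2\bigr)
-2\bigl(\mu,\dv(b\mu+(b'-b)m')\bigr)_{-s-1}
+\e^2\sum_j\|\dv(\sigma_j\mu)\|_*^2\Bigr]dr+dM,
\]
where $M$ is a martingale with $d[M]\le4\e^2K^2\Theta\|\mu\|_{-s}^2dr$. Since $H^s$ is an
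algebra, $\|b\mu\|_{-s}\le C\|\mu\|_{-s}$. Also $\|(b'-b)m'\|_{-s}\le Ca$, with
$a=\la|b'-b|^2,m'\ra^{1/2}$. As $\e K\le1/4$, Young's inequality yields
\[
d\Theta\le\bigl[-\tfrac12\|\mu\|_{-s}^2+C\Theta+Ca\sqrt\Theta\,\bigr]dr+dM,
\qquad d[M]\le\tfrac14\Theta\|\mu\|_{-s}^2\,dr .
\]
By Gronwall's lemma, $\theta=\sup_{[t,\tau]}\E\Theta_r$ satisfies
$\theta\le C\,\E\Theta_t+C\sqrt\theta\int_t^\tau(\E a_r^2)^{1/2}dr$. This gives $(i)$. If
$a=0$, then $d(\Theta^2)\le C\Theta^2dr+2\Theta\,dM$, which gives $(ii)$.

For $(iii)$, take instead $\mu=m-\bar m$. It solves
\[
d\mu=\bigl[\tfrac12\Delta\mu-\dv(b\mu)+\tfrac12\kappa\e^2\Delta m\bigr]dr
-\e\sum_j\dv(\sigma_jm)\,dW^j .
\]
Since $\|m\|_{-s}\le C$, the same computation gives
$d\Theta\le[-\frac12\|\mu\|_{-s}^2+C\Theta+C\e^2]dr+dM$, now with $d[M]\le C\e^2\Theta\,dr$.
We conclude by the Burkholder--Davis--Gundy and Gronwall inequalities.
\end{proof}

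\subsection{The backward equation}
Let $h$ be progressively measurable with $\E\int\|h_r\|_s^2dr<\infty$, and consider
\begin{equation}\label{eq:lin}
du_r=-[\nu\Delta u_r+\e Sz_r+h_r]\,dr+\sum_jz_r^j\,dW_r^j+dN_r,
\qquad u_T\in L^2(\cG_T;H^{s+1}).
\end{equation}
A solution consists of progressively measurable processes $u$ and $z$ such that
$\E\int(\|u_r\|_{s+2}^2+|z_r|^2)dr$ is finite. Each coefficient $u^k=\la c_k,u\ra$ must be
c\`adl\`ag and satisfy the $k$-th component of \eqref{eq:lin}, for a square integrable
martingale $N^k$ with $[N^k,W^j]=0$ for all $j$.

\begin{lem}\label{lem:backward}
$(i)$ Every solution satisfies, for $t\le\tau\le T$,
\begin{multline}\label{eq:energy}
\|u_t\|_{s+1}^2+\frac34\E_t\int_t^\tau\bigl(\|u_r\|_{s+2}^2+|z_r|^2\bigr)dr\\
\le\E_t\Bigl[\|u_\tau\|_{s+1}^2
+2\int_t^\tau\bigl(\|u_r\|_{s+1}^2+(u_r,h_r)_{s+1}\bigr)dr\Bigr].
\end{multline}

$(ii)$ For every controlled state \eqref{eq:state},
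\[
\E_t\bigl[u_\tau(X_\tau)-u_t(X_t)\bigr]
=\E_t\int_t^\tau\bigl(\alpha_r\cdot\nabla u_r(X_r)-h_r(X_r)\bigr)dr .
\]

$(iii)$ If $\Psi:H^{s+1}\to H^s$ is Lipschitz, then \eqref{eq:lin} with the source
$h_r+\Psi(u_r)$ has a unique solution for each terminal condition.
\end{lem}

\begin{proof}
\textit{First Step.} It\^o's formula for $(u^k)^2$ gives, after dropping the bracket of $N^k$,
\begin{equation}\label{eq:mode}
(u_t^k)^2+\E_t\int_t^\tau\sum_j\la c_k,z_r^j\ra^2dr
\le\E_t\Bigl[(u^k_\tau)^2+2\int_t^\tau u_r^k\la c_k,\nu\Delta u_r+\e Sz_r+h_r\ra\,dr\Bigr].
\end{equation}
We sum with the weights $\lambda_k^{2s+2}$. By Lemma \ref{lem:key},
\[
2\e(u,Sz)_{s+1}\le2\e K\|u\|_{s+2}|z|\le\tfrac14\bigl(\|u\|_{s+2}^2+|z|^2\bigr),
\]
and \eqref{eq:energy} follows.

\textit{Second Step.} Let $\Pi_n$ be the projection on the modes $|k|_\infty<n$. The product
rule applied to each $u^k_rc_k(X_r)$ shows that the drift of $(\Pi_nu_r)(X_r)$ is
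\[
\bigl(\alpha_r\cdot\nabla\Pi_nu_r-\Pi_nh_r+\e S\Pi_nz_r-\e\Pi_nSz_r\bigr)(X_r).
\]
The Laplacians have cancelled because $\Delta$ commutes with $\Pi_n$. By Lemma \ref{lem:key},
both $S\Pi_nz$ and $\Pi_nSz$ tend to $Sz$ in $L^2(dr\otimes\bP;H^s)$. Since $H^s$ embeds in
the continuous functions, $(ii)$ follows by letting $n\to\infty$.

\textit{Third Step.} Without the terms $\e Sz$ and $\Psi(u)$, the modes are decoupled. We
solve them by
\[
u_t^k=\E_t\Bigl[e^{-4\pi^2\nu|k|^2(T-t)}u_T^k
+\int_t^Te^{-4\pi^2\nu|k|^2(r-t)}\la c_k,h_r\ra\,dr\Bigr].
\]
The Kunita--Watanabe decomposition provides $z$ and $N$. The required integrability follows
by summing \eqref{eq:mode}, after applying Young's inequality to each mode.

Now map $(u,z)$ to the solution $(\tilde u,\tilde z)$ of the decoupled equation with source
$\e Sz+h+\Psi(u)$. For two inputs, the same computation with the weight $e^{\omega r}$ gives
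\[
\E\int e^{\omega r}\bigl((\omega-2)\|\delta\tilde u_r\|_{s+1}^2+|\delta\tilde z_r|^2\bigr)dr
\le\E\int e^{\omega r}\bigl(C\|\delta u_r\|_{s+1}^2+\tfrac18|\delta z_r|^2\bigr)dr,
\]
where $\delta$ denotes differences. For large $\omega$ this is a contraction, which proves
$(iii)$.
\end{proof}

\subsection{Best responses belong to the Cameron--Martin space}

\begin{prop}\label{prop:best}
There is a constant $R$, depending only on $d,s,T,H,f,g$, with the following property. For
every environment $m$, equation \eqref{eq:HJ} with $u_T=g(m_T)$ has a unique solution that is
bounded in $H^{s+1}$. With $b=-\partial_pH(\cdot,\nabla u)$, it satisfies
\begin{equation}\label{eq:R}
\|u_t\|_{s+1}+\|b_t\|_s+\E_t\int_t^T\bigl(\|u_r\|_{s+2}^2+|z_r|^2\bigr)dr\le R.
\end{equation}
For every control $\alpha$ and $t\le\tau\le T$,
\begin{multline}\label{eq:verif}
\E_t\Bigl[\int_t^\tau\bigl(L(X_r,\alpha_r)+f(X_r,m_r)\bigr)dr+u_\tau(X_\tau)\Bigr]\\
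=\E_t\Bigl[u_t(X_t)+\int_t^\tau\ell\bigl(X_r,\alpha_r,\nabla u_r(X_r)\bigr)dr\Bigr].
\end{multline}
In particular, $m$ is an equilibrium if and only if it solves \eqref{eq:FP} with this
drift $b$.
\end{prop}

\begin{proof}
\textit{First Step.} Let $u$ be a bounded solution on some interval ending at $T$. Identity
\eqref{eq:verif} is Lemma \ref{lem:backward}$(ii)$. By \eqref{eq:ell}, $u$ is the value of
the player, and $\alpha_r=b_r(X_r)$ is the only optimal control. Together with Lemma
\ref{lem:forward}, this gives the last assertion.

Start two states from $x$ and $y$ at time $t$, and give both of them the control process that
is optimal for $x$. Since $\sum_j\|\sigma_j\|^2_{\mathcal C^1}<\infty$, we have
$\E_t|X_r^x-X_r^y|^2\le C|x-y|^2$. The functions $L,f,g$ are uniformly Lipschitz in space, so
$u_t(y)-u_t(x)\le C|x-y|$. Thus $\|\nabla u_t\|_\infty$ is bounded in terms of the data. By
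\eqref{eq:moser}, the source $h=f(m)-H(\cdot,\nabla u)$ satisfies
$\|h\|_s\le C(1+\|u\|_{s+1})$. We insert
$2(u,h)_{s+1}\le\frac14\|u\|_{s+2}^2+4\|h\|_s^2$ in \eqref{eq:energy}. Gronwall's lemma and
\eqref{eq:moser} then give \eqref{eq:R}.

\textit{Second Step.} Let $\pi$ be the projection on the ball of radius $R+1$ in $H^{s+1}$.
The map $\Psi(u)=-H(\cdot,\nabla\pi(u))$ is bounded and Lipschitz from $H^{s+1}$ to $H^s$.
Lemma \ref{lem:backward} provides a solution $u$ of the truncated equation. By
\eqref{eq:energy}, it is bounded and satisfies
$\|u_t\|_{s+1}^2\le\E_t\|u_\tau\|_{s+1}^2+C'(\tau-t)$ for some $C'$. If the truncation is
inactive on $[\tau,T]$, then $\|u_\tau\|_{s+1}\le R$ by the first step, so the truncation is
also inactive for $t\ge\tau-1/C'$. Starting from $\tau=T$, we obtain existence in finitely
many steps. Two bounded solutions solve a common truncated equation, so they coincide.
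\end{proof}

\section{Unique solvability of the noisy game}\label{se:4}

In this section $\e\in(0,\e_0]$ is fixed, constants may depend on it, and (A3) is not used.

\begin{thm}\label{thm:unique}
Assume \emph{(A1)--(A2)}. There are a Borel map $U^\e:[0,T]\times\PP\to H^{s+1}$ and a
constant $\Lambda_\e$ such that
\begin{equation}\label{eq:lip}
\|U^\e(t,m)\|_{s+1}\le R,\qquad\|U^\e(t,m)-U^\e(t,m')\|_{s+1}\le\Lambda_\e\|m-m'\|_*,
\end{equation}
and such that the following holds. On every set-up, for every $t$ and every
$\cG_t$-measurable initial condition, the game has exactly one equilibrium $m$. The value of
the player is $u_r=U^\e(r,m_r)$. The equilibrium is the unique solution of \eqref{eq:FP} with
\begin{equation}\label{eq:closed}
b_r=\beta(r,m_r),\qquad\beta(r,m):=-\partial_pH\bigl(\cdot,\nabla U^\e(r,m)\bigr),
\end{equation}
and it is adapted to the filtration generated by $m_t$ and by the increments of $W$.
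\end{thm}

\subsection{Change of measure}
Consider a set-up $(\Omega,(\cG_t),\mathbf Q)$ with Brownian motions $Y=(Y^j)$. A \emph{free
flow} on $[t_0,T]$ is a solution of \eqref{eq:FP} driven by $Y$, with zero drift. Let $\cB$
be the set of drifts bounded by $R$ in $H^s$. For $b\in\cB$, put $b^j=(b,\sigma_j)_s$ and
\[
\frac{d\bP^b}{d\mathbf Q}=\exp\Bigl(\frac1\e\sum_j\int_{t_0}^Tb_r^j\,dY_r^j
-\frac1{2\e^2}\int_{t_0}^T\|b_r\|_s^2\,dr\Bigr),\qquad
dW_r^{b,j}=dY_r^j-\frac1\e b_r^j\,dr .
\]
By Girsanov's theorem, $(\bP^b,W^b)$ is again a set-up. Since $\sum_jb^j\sigma_j=b$, every
free flow solves \eqref{eq:FP} on this set-up with the drift $b$.

Given a free flow $m$, let $u^{m,b}$ be the solution of \eqref{eq:HJ} on the set-up
$(\bP^b,W^b)$, and let
\[
\Phi_m(b)=-\partial_pH(\cdot,\nabla u^{m,b}).
\]
By Proposition \ref{prop:best}, $\Phi_m$ maps $\cB$ into itself. If $b$ is a fixed point,
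then $m$ is an equilibrium under $\bP^b$. The proof of the next lemma is postponed to
Subsection \ref{subse:aux}.

\begin{lem}\label{lem:volterra}
Let $m,m'$ be free flows, $b,b'\in\cB$, $\eta>0$ and $\rho_r=\eta+\|m_r-m'_r\|_*$. Define
\[
D(t)=\operatorname*{ess\,sup}_{[t,T]\times\Omega}
\frac{\|u_r^{m,b}-u_r^{m',b'}\|_{s+1}}{\rho_r},\qquad
A(t)=\operatorname*{ess\,sup}_{[t,T]\times\Omega}\frac{\|b_r-b'_r\|_s}{\rho_r}.
\]
Set $\iota=0$ if $m=m'$, and $\iota=1$ otherwise. Then
\[
D(t)^2\le C\Bigl(\iota+\int_t^TA(r)^2dr\Bigr),\qquad t_0\le t<T,
\]
where $C$ depends only on $\e$ and on the data.
\end{lem}

\subsection{Proof of Theorem \ref{thm:unique}}
\textit{First Step.} We apply Lemma \ref{lem:volterra} with $m'=m$ and $\eta=1$. The map
$u\mapsto\partial_pH(\cdot,\nabla u)$ is Lipschitz from the ball of radius $R$ in $H^{s+1}$
to $H^s$. Hence the $n$-th iterate of $\Phi_m$ has Lipschitz constant at most
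$((CT)^n/n!)^{1/2}$ for the essential supremum norm. Therefore $\Phi_m$ has a unique fixed
point $b^m\in\cB$. We write $u^m=u^{m,b^m}$.

Next, we apply the lemma to two free flows and to their fixed points. Then $A\le CD$, and
Gronwall's lemma gives $D\le\Lambda_\e$, uniformly in $\eta$. We let $\eta\to0$ and use the
right continuity of the Fourier coefficients. For every $t\in[t_0,T]$, this gives
\begin{equation}\label{eq:liprandom}
\|u^m_t-u^{m'}_t\|_{s+1}\le\Lambda_\e\|m_t-m'_t\|_*\quad\text{almost surely}.
\end{equation}
For $t=T$ we used (A2), enlarging $\Lambda_\e$ if needed.
\vskip4pt

\textit{Second Step.} Consider the free flow issued from a deterministic measure at time $t$.
We first build the fixed point in the augmented filtration generated by the increments of $Y$
after $t$. Then $N=0$ by martingale representation, and $u^m_t$ is deterministic and does not
depend on the set-up. We call it $U^\e(t,m_t)$. The same processes solve the equations in the
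larger filtration $(\cG_r)$. By uniqueness, they give the fixed point there too. The bounds
\eqref{eq:lip} follow from \eqref{eq:R} and \eqref{eq:liprandom}.

We claim that, for every free flow on $[t_0,T]$ and every $t\geq t_0$,
\begin{equation}\label{eq:markov}
u_t^m=U^\e(t,m_t)\quad\text{almost surely}.
\end{equation}
The values of $b$ before $t$ do not affect the conditional expectations given $\cG_t$ under
$\bP^b$. The restriction of $b^m$ to $[t,T]$ is thus the fixed point on that interval, and we
may take $t_0=t$. If $m_t$ takes finitely many values, then \eqref{eq:markov} follows by
pasting the corresponding fixed points. In general, we approximate $m_t$ uniformly by such
variables and use \eqref{eq:lip} and \eqref{eq:liprandom}.

Applying \eqref{eq:markov} at times $r\downarrow t$ to a flow with deterministic initial
condition, we see that each Fourier coefficient of $U^\e$ is right continuous in time. Hence
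$U^\e$ is Borel. We also get $b^m_r=\beta(r,m_r)$ almost everywhere.
\vskip4pt

\textit{Third Step.} Fix any set-up $(\bP,W)$ and an initial condition. For $b\in\cB$, let
$m[b]$ solve \eqref{eq:FP}. By \eqref{eq:lip} and Lemma \ref{lem:forward}$(i)$,
\[
\E\bigl\|\beta(\tau,m[b]_\tau)-\beta(\tau,m[b']_\tau)\bigr\|_s^2
\le C\int_t^\tau\E\|b_r-b_r'\|_s^2\,dr .
\]
Picard iteration shows that \eqref{eq:FP} with the drift \eqref{eq:closed} has a unique
solution. Starting the iteration from $b=0$ gives the stated adaptedness.

It remains to identify this solution with the equilibria. Let $m$ solve \eqref{eq:FP} with
some $b\in\cB$. Put $dY^j=dW^j+\e^{-1}b^jdr$, and let $\mathbf Q$ be the Girsanov measure
under which $Y$ is Brownian. Then $m$ is a free flow and $(\bP^b,W^b)=(\bP,W)$.

If $m$ is an equilibrium, we can take for $b$ the best response, by Proposition
\ref{prop:best}. Then $b=\Phi_m(b)$, so $b=b^m$ and \eqref{eq:closed} holds. Conversely, if
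\eqref{eq:closed} holds, then $b=b^m$ by the second step, and $m$ is an equilibrium. In both
cases $u_r=U^\e(r,m_r)$ by \eqref{eq:markov}.\qed

\subsection{Proof of the auxiliary lemma}\label{subse:aux}
\begin{proof}[Proof of Lemma \ref{lem:volterra}]
Write $(u,z,N)$ and $(u',z',N')$ for the two solutions.

\textit{First Step.} We transfer the bound on $(u',z')$ from $\bP^{b'}$ to $\bP^b$, by a
standard argument from the theory of BMO martingales \cite{Kaz}. Let
$a_r=\|u'_r\|_{s+2}^2+|z'_r|^2$. By \eqref{eq:R},
\[
\E_t^{b'}\Bigl[\Bigl(\int_t^Ta_r\,dr\Bigr)^2\Bigr]
=2\,\E_t^{b'}\int_t^Ta_r\,\E_r^{b'}\Bigl[\int_r^Ta_{r'}\,dr'\Bigr]dr\le2R^2 .
\]
The conditional density of $\bP^b$ with respect to $\bP^{b'}$, given $\cG_t$, has conditional
second moment at most $\exp(4R^2T/\e^2)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bmo}
\E_t^b\int_t^Ta_r\,dr\le C .
\end{equation}
The components of $N'$ remain local martingales under $\bP^b$, as they are orthogonal to the
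Brownian motions. By the equation and \eqref{eq:bmo}, their suprema are square integrable.
Since $dW^{b',j}=dW^{b,j}+\e^{-1}(b^j-b'^j)dr$, the difference $w=u-u'$ solves \eqref{eq:lin}
under $\bP^b$, with the source $h^1+h^2$ given by
\[
h^1=f(m)-f(m')-H(\cdot,\nabla u)+H(\cdot,\nabla u'),\qquad
h^2=\frac1\e\sum_j(b^j-b'^j)z'^j .
\]

\textit{Second Step.} We have
\[
\|w_T\|_{s+1}\le C\iota\rho_T,\qquad\|h^1\|_s\le C(\iota\rho+\|w\|_{s+1}),\qquad
\|h^2\|_{s+1}\le\e^{-1}\|b-b'\|_s|z'|.
\]
Inequality \eqref{eq:energy} therefore gives
\[
\|w_t\|_{s+1}^2\le C\,\E_t^b\Bigl[\iota\rho_T^2+\int_t^T\bigl(\iota+D(r)^2\bigr)\rho_r^2\,dr
+D(t)\int_t^TA(r)\rho_r^2|z_r'|\,dr\Bigr].
\]
Under $\bP^b$, both free flows solve \eqref{eq:FP} with the same drift $b$. Lemma
\ref{lem:forward}$(ii)$ yields $\E_t^b\rho_r^4\le C\rho_t^4$. By the Cauchy--Schwarz
inequality and \eqref{eq:bmo},
\[
\frac{\|w_t\|_{s+1}^2}{\rho_t^2}\le
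C\Bigl[\iota+\int_t^TD(r)^2dr+D(t)\Bigl(\int_t^TA(r)^2dr\Bigr)^{1/2}\Bigr].
\]
The right-hand side is deterministic and non-increasing in $t$, so it bounds $D(t)^2$. Since
$D\le2R/\eta$ is finite, Young's inequality and Gronwall's lemma complete the proof.
\end{proof}

\section{Application to selection}\label{se:5}

From now on (A1)--(A3) hold and $0<\e\le\e_0$. Constants denoted by $C$ do not depend on $\e$.

\subsection{The equilibrium minimizes the noisy potential}
For a solution $m$ of \eqref{eq:FP} on $[t,T]$ with a drift $b$, let
\[
J^\e(m,b)=\E\Bigl[\int_t^T\bigl(\la L(\cdot,b_r),m_r\ra+F(m_r)\bigr)dr+G(m_T)\Bigr].
\]
For a deterministic initial condition $(t,m)$, we define $V^\e(t,m)$ as the cost $J^\e$ of
the equilibrium. By the Picard construction above, it does not depend on the set-up. We set
\[
\cR_t(m,m')=V^\e(t,m')-V^\e(t,m)-\la U^\e(t,m),m'-m\ra .
\]

\begin{prop}\label{prop:optimal}
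The equilibrium minimizes $J^\e$ among all drifts, for the given initial condition. Moreover,
for all $t\in[0,T]$ and $m,m'\in\PP$,
\begin{equation}\label{eq:semi}
-\Lambda_\e\|m'-m\|_*^2\le\cR_t(m,m')\le C\|m'-m\|_*^2 .
\end{equation}
Thus $U^\e$ is the derivative of $V^\e$, and $V^\e$ is semi-concave uniformly in $\e$.
\end{prop}

\begin{proof}
\textit{First Step.} For $t\le\tau$, let $J_{t,\tau}$ be defined as $J^\e$, with the horizon
$\tau$ and the terminal cost $V^\e(\tau,\cdot)$. Every equilibrium $(m,b)$, even with a
random initial condition, satisfies
\begin{equation}\label{eq:flow}
J_{t,\tau}(m,b)=\E\,V^\e(t,m_t).
\end{equation}
Indeed, for $\tau=T$ and $m_t$ taking finitely many values, this follows from Theorem
\ref{thm:unique} and the independence of the increments of $W$. It extends to any $m_t$,
because Lemma \ref{lem:forward}$(i)$, \eqref{eq:lip} and Gronwall's lemma make the equilibrium
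Lipschitz in its initial condition, in mean square. Subtracting the identities at times $t$
and $\tau$ gives the general case.

Let $(m',b')$ be any solution of \eqref{eq:FP} on the same set-up, and let
$u_r=U^\e(r,m_r)$. We apply \eqref{eq:verif} to the states with conditional laws $m'$ and
$m$, and subtract. Using \eqref{eq:flow}, we get
\begin{multline}\label{eq:expand}
J_{t,\tau}(m',b')=\E\bigl[V^\e(t,m_t)+\la u_t,m'_t-m_t\ra\bigr]
+\E\int_t^\tau\la\ell(\cdot,b'_r,\nabla u_r),m_r'\ra\,dr\\
+\E\Bigl[\int_t^\tau\cR^F(m_r,m'_r)\,dr+\cR_\tau(m_\tau,m_\tau')\Bigr].
\end{multline}
Here $\cR^F(m,m')=F(m')-F(m)-\la f(m),m'-m\ra$. By (A2)--(A3), $|\cR^F|$ and $|\cR_T|$ are
bounded by $C\|m'-m\|_*^2$.
\vskip4pt

\textit{Second Step.} We prove by backward induction that
\begin{equation}\label{eq:induction}
|\cR_\tau(m,m')|\le\Lambda_\e\|m'-m\|_*^2\qquad\text{for all }m,m'\in\PP.
\end{equation}
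This holds at $\tau=T$, since $U^\e(T,\cdot)=g$. Assume that it holds at some $\tau$. In
\eqref{eq:expand}, the term containing $\ell$ is at least
$c\,\E\int_t^\tau\la|b'_r-b_r|^2,m'_r\ra dr$. We estimate the last line by Lemma
\ref{lem:forward}$(i)$, whose constant does not depend on $b'$. We find $\theta>0$ and
$C_\e$, depending only on $\Lambda_\e$ and on the data, such that, when $\tau-t\le\theta$,
\begin{equation}\label{eq:step}
J_{t,\tau}(m',b')\ge\E\bigl[V^\e(t,m_t)+\la u_t,m_t'-m_t\ra-C_\e\|m'_t-m_t\|_*^2\bigr].
\end{equation}
Take deterministic initial conditions, and let $(m',b')$ be an equilibrium as well. By
\eqref{eq:flow}, we obtain $\cR_t(m,m')\ge-C_\e\|m'-m\|_*^2$ for all $m,m'\in\PP$. On the
other hand,
\[
\cR_t(m,m')+\cR_t(m',m)=\la U^\e(t,m')-U^\e(t,m),m'-m\ra\le\Lambda_\e\|m'-m\|_*^2 .
\]
So $|\cR_t(m,m')|\le(C_\e+\Lambda_\e)\|m'-m\|_*^2$. Hence $V^\e(t,\cdot)$ is differentiable
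along segments, with derivative $U^\e(t,\cdot)$. Integrating along a segment and using
\eqref{eq:lip}, we recover \eqref{eq:induction} at time $t$, with the same constant
$\Lambda_\e$. The step $\theta$ therefore does not shrink, and \eqref{eq:induction} holds on
$[0,T]$.
\vskip4pt

\textit{Third Step.} Let $(m',b')$ be arbitrary, and let $(t_i)$ be a subdivision of $[t,T]$
with mesh at most $\theta$. On $[t_i,t_{i+1}]$, we apply \eqref{eq:step} with the equilibrium
issued from $m'_{t_i}$. This gives $J_{t_i,t_{i+1}}(m',b')\ge\E\,V^\e(t_i,m'_{t_i})$. Summing
over $i$ yields $J^\e(m',b')\ge\E\,V^\e(t,m'_t)$, which is the optimality of the equilibrium.

Finally, we use \eqref{eq:expand} with $\tau=T$, $b'=b$ and deterministic initial conditions.
The term containing $\ell$ vanishes, and the left-hand side is at least $V^\e(t,m'_t)$. By
Lemma \ref{lem:forward}$(i)$, the last line is at most $C\|m'_t-m_t\|_*^2$, with $C$
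independent of $\e$. This is the upper bound in \eqref{eq:semi}.
\end{proof}

\subsection{Selection of the minimizers}
Distances between trajectories are taken for the metric $\sup_rd_{W_1}(m_r,m'_r)$.

\begin{thm}\label{thm:selection}
Assume \emph{(A1)--(A3)}. Then
\begin{equation}\label{eq:values}
\sup_{[0,T]\times\PP}|V^\e-V|\le C\e .
\end{equation}
Let $m^\e$ be the equilibrium issued from $(t,m)\in[0,T]\times\PP$. For every $\eta>0$, there
is a constant $C_\eta$, which may depend on $(t,m)$ but not on $\e$, such that
\[
\bP\bigl(\dist(m^\e,\cM(t,m))>\eta\bigr)\le C_\eta\,\e .
\]
In particular, for every $t$ and $\mathbb P$ almost every $m$, $m^\e$ converges in
probability to the unique optimal trajectory $m^*$.
\end{thm}

\begin{proof}
\textit{First Step.} For $b\in\cB$, the function $L(\cdot,b_r)$ is bounded in $H^s$. Moreover,
$F$ and $G$ are Lipschitz for $\|\cdot\|_*$. Lemma \ref{lem:forward}$(iii)$ thus gives
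\[
\bigl|J^\e(m[b],b)-\E\,J^0(b)\bigr|\le C\e,
\]
where $J^0$ is evaluated on each realization of $b$.

Let $b^*$ be a minimizer of $J^0$. The function $u^*$ in Proposition \ref{prop:CD}$(i)$ is
the value of the player in the environment $m^*$. Proposition \ref{prop:best} with $\e=0$
shows that $b^*\in\cB$. Calling $b^\e$ the equilibrium drift, we deduce from Proposition
\ref{prop:optimal} that
\begin{equation}\label{eq:chain}
V(t,m)\le\E\,J^0(b^\e)\le V^\e(t,m)+C\e\le J^\e(m[b^*],b^*)+C\e\le V(t,m)+2C\e .
\end{equation}
This proves \eqref{eq:values}.
\vskip4pt

\textit{Second Step.} We claim that there is $\delta>0$ with the following property. If
$b\in\cB$ is deterministic and $J^0(b)\le V(t,m)+\delta$, then the solution of \eqref{eq:FP0}
lies within $\eta/2$ of $\cM(t,m)$.

Otherwise there is a minimizing sequence $(b^n)$ in $\cB$ whose trajectories $\bar m^n$ stay
at distance at least $\eta/2$ from $\cM(t,m)$. These trajectories are uniformly
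$1/2$-H\"older for $d_{W_1}$. Along a subsequence, $\bar m^n\to\bar m$ uniformly, for
$d_{W_1}$ and hence in $H^{-s}$, and $b^n\rightharpoonup b$ in $L^2([t,T];H^s)$. The pair
$(\bar m,b)$ solves \eqref{eq:FP0}. Also,
$\int_t^T\la L(\cdot,b^n_r),\bar m_r^n-\bar m_r\ra dr\to0$. The functional
$b\mapsto\int_t^T\la L(\cdot,b_r),\bar m_r\ra dr$ is convex and continuous, hence weakly lower
semi-continuous. So $J^0(b)\le V(t,m)$ and $\bar m\in\cM(t,m)$, a contradiction.
\vskip4pt

\textit{Third Step.} The variable $J^0(b^\e)-V(t,m)$ is non-negative. By \eqref{eq:chain}, it
exceeds $\delta$ with probability at most $2C\e/\delta$. Let $\bar m^\e$ solve \eqref{eq:FP0}
with the drift $b^\e$. By Lemma \ref{lem:forward}$(iii)$ and the uniform equivalence of the
two metrics on $\PP$, the distance between $m^\e$ and $\bar m^\e$ exceeds $\eta/2$ with
probability at most $C_\eta\e^2$. The second step now gives the announced bound. The last
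assertion follows from Proposition \ref{prop:CD}$(iii)$.
\end{proof}

\begin{rem}
Suppose that a closed group of translations preserves $H,f,g$ and the initial measure, and
that it acts transitively on $\cM(t,m)$. Translations are isometries of $H^s$, so they
preserve the law of the noise. By uniqueness, they also preserve the law of $m^\e$. This law
therefore converges to the only invariant probability on $\cM(t,m)$: the limit is a uniformly
chosen minimizer.
\end{rem}

\subsection{Convergence to the weak solution of the master equation}
We center the value of the game by letting
$\widetilde U^\e(t,m)=U^\e(t,m)-\int_{\T}U^\e(t,m)\,dx$.

\begin{thm}\label{thm:master}
Assume \emph{(A1)--(A3)}. For every $t\in[0,T]$ and $\mathbb P$ almost every $m$,
\[
U^\e(t,m)\to u_t^*\quad\text{and}\quad\widetilde U^\e(t,m)\to\mathcal V(t,m)
\qquad\text{in }\mathcal C^2(\T),\text{ as }\e\to0 .
\]
If $s\ge(q+1)d$, then
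\begin{equation}\label{eq:rate}
\sup_{0\le t\le T}\int_{\PP}\bigl\|\widetilde U^\e(t,m)-\mathcal V(t,m)\bigr\|_{L^2(\T)}^2\,
d\mathbb P(m)\le C\e .
\end{equation}
\end{thm}

\begin{proof}
\textit{First Step.} Fix $m$ with a continuous positive density, at which Proposition
\ref{prop:CD}$(iii)$ applies. By \eqref{eq:lip}, the family $(U^\e(t,m))_\e$ is relatively
compact in $\mathcal C^2$. Let $\bar u$ be a limit point as $\e\to0$. By \eqref{eq:semi} and
\eqref{eq:values},
\[
V(t,m')\le V(t,m)+\la\bar u,m'-m\ra+C\|m'-m\|_*^2,\qquad m'\in\PP .
\]
Choosing $m'=m+yc_k$, with $y$ small and of either sign, we get
$\la\bar u,c_k\ra=\la u_t^*,c_k\ra$ for all $k\ne0$. So $\bar u-u_t^*$ is constant.

To identify the constant, introduce the bounded continuous functional
\[
\Xi(\mu)=\int_t^T\bigl(\la f(\mu_r),\mu_r\ra-F(\mu_r)\bigr)dr+\la g(\mu_T),\mu_T\ra-G(\mu_T)
\]
on trajectories. By \eqref{eq:verif},
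\[
\la U^\e(t,m),m\ra=V^\e(t,m)+\E\,\Xi(m^\e),\qquad\la u_t^*,m\ra=V(t,m)+\Xi(m^*).
\]
Theorem \ref{thm:selection} gives $\la\bar u,m\ra=\la u_t^*,m\ra$. Hence $\bar u=u^*_t$.
\vskip4pt

\textit{Second Step.} Let $\gamma$ be the law of the series \eqref{eq:series}, which converges
uniformly almost surely. Its sum is positive on $\T$ with some probability $\gamma_0>0$,
because $\sqrt2\sum|k|^{-qd}|\xi_k|<1$ with positive probability. If the sum is positive, so
are the partial sums of large order. If infinitely many partial sums are positive, then the
sum is non-negative. For a continuous $\varphi\ge0$ on $\PP$, Fatou's lemma therefore gives
\[
\int\varphi\,d\mathbb P=\lim_n\int\varphi\,d\mathbb P_n
\le\gamma_0^{-1}\int_{\PP}\varphi\,d\gamma .
\]
Thus $\mathbb P\le\gamma_0^{-1}\gamma$ on $\PP$.
\vskip4pt

\textit{Third Step.} Fix $k\ne0$ and freeze all the coefficients of $m$ except
$y=\la c_k,m\ra$. The values of $y$ for which $m\in\PP$ form an interval
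$I\subset[-\sqrt2,\sqrt2]$. Regard $V^\e(t,m)$ and $V(t,m)$ as functions $v^\e(y)$ and $v(y)$
on $I$. We have $\|c_k\|_*=\lambda_k^{-s-1}$. By \eqref{eq:lip} and \eqref{eq:semi}, $v^\e$ is
$R\lambda_k^{-s-1}$-Lipschitz and $v^\e(y)-C\lambda_k^{-2s-2}y^2$ is concave. By
\eqref{eq:values}, $v$ has the same two properties.

Hence the derivative of $w=v^\e-v$ has supremum norm and total variation at most
$C\lambda_k^{-s-1}$. We integrate by parts, as in the error analysis of scalar conservation
laws \cite{NT}:
\[
\int_I|w'|^2dy\le\|w\|_\infty\bigl(2\|w'\|_\infty+\operatorname{Var}_I(w')\bigr)
\le C\e\lambda_k^{-s-1}.
\]
Under $\gamma$, the coordinate $y$ is independent of the others, and its density is bounded
by $|k|^{qd}$. Moreover, $w'=\la\widetilde U^\e(t,m)-\mathcal V(t,m),c_k\ra$ for $\mathbb P$
almost every $m$. Fubini's theorem and the second step give
\[
\int_{\PP}\la\widetilde U^\e(t,m)-\mathcal V(t,m),c_k\ra^2\,d\mathbb P(m)
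\le C\e\,|k|^{qd-s-1}.
\]
When $s\ge(q+1)d$, the right-hand side is summable over $k\neq0$. Parseval's identity yields
\eqref{eq:rate}.
\end{proof}

\end{document}
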